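\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\G{\mathsf{\Gamma}}
\def\ep{\varepsilon}
\def\gl{\mathrm{gl}}
\def\gh{\mathrm{gh}}
\def\Sym{\mathrm{Sym}}
\def\tr{\mathrm{tr}}
\def\half{\tfrac12}

\title{Convergence of the planar beta function of Yang--Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the minimally subtracted beta function of four-dimensional $SU(N)$ Yang--Mills theory is a convergent power series in the planar limit, and that all orders of its $1/N$ expansion converge in a common disc. At finite $N$ its Borel transform is holomorphic in a disc of radius proportional to $N$, so that any given renormalon is absent once $N$ is large.
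\end{abstract}

\section{Introduction}

The beta function of a non-abelian gauge theory tells how the coupling depends on the energy scale. In practice it is computed in dimensional regularization with minimal subtraction, where five coefficients are known \cite{BCK17,HRUVV17}. This scheme also has the cleanest mathematical description. Connes and Kreimer identified it with a Birkhoff decomposition \cite{CK}, and van Suijlekom showed that, modulo the Slavnov--Taylor identities, their coproduct closes on the Green's functions of a gauge theory \cite{Sui07,Sui08}. Renormalization thus amounts to a rescaling of the fields and a diffeomorphism of a single coupling, governed by the beta function. These are formal power series, however, and the algebra does not say whether the beta function is a function.

There are two reasons why it might not be. The number of graphs with $L$ loops grows like $L!$, and single graphs with many subdivergences can be of size $L!$ after renormalization. The first effect disappears in the planar limit \cite{Hoo74,KNN77}. The second, which produces the {\it renormalons}, does not. It has long been suspected that minimal subtraction keeps renormalons out of the beta function. Whether this series converges is the first of the open problems that close Beneke's review \cite{Ben99}. Convergence in the planar limit has been conjectured \cite{Aus01}, while Di Pietro and Serone \cite{DS20}, who consider the theory with quarks, argue for divergence even at large $N$.

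Convergence is known for the first terms of the expansion in a large number of flavours \cite{PP84,Gra18}, and there is numerical evidence against renormalons in $\phi^4$ theory \cite{DM22}. The rigorous large-order bounds for renormalized series \cite{CR81,FMRS85,Kop10} have the form $C^LL!$ and leave room for renormalons. The constructions of planar theories \cite{Hoo82,Riv84,GN85} give convergent expansions, but in an infinite family of running couplings rather than in one renormalized coupling.

Here we settle the question for pure Yang--Mills theory at every order in $1/N$. Write $\beta(a)=\sum b_{L,h}N^{-2h}a^{L+1}$ in terms of the 't~Hooft coupling $a=g^2N/16\pi^2$. We show that
$$
|b_{L,h}|\le C^L L^{2h}
$$
with an absolute constant $C$. So the planar beta function, and each correction to it, converges for $|a|<1/C$. At finite $N$ the Borel transform is holomorphic for $|t|<N/(eC)$. Renormalons would sit at the non-zero integer multiples of $3/11$, independently of $N$. The singularity expected from instanton--anti-instanton pairs sits at $t=N$ \cite{Ben99}, so our radius has the predicted order of magnitude. We do not treat quarks, and we do not prove that the series diverges at finite $N$.

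Two ideas are borrowed. The first is that the renormalization group functions of minimal subtraction can be recovered from the critical exponents in $4-2\ep$ dimensions. This is the basis of the large-flavour computations reviewed in \cite{Gra18}, and is used in \cite{DS20} to explain their convergence. (For a fermionic model with a cutoff, convergence of an $\ep$-expansion was proved in \cite{GMR21}.) The second is to subtract a subgraph only where it is much smaller than its surroundings, and to collect the subtracted terms into running vertices \cite{GN85,Riv91}. Our main technical result is an exponential bound for graphs subtracted in this way, valid for massless gauge fields in complex dimension. It requires the scaling exponents to balance at each vertex. The Slavnov--Taylor identities provide this balance at the fixed point. They also provide the equations that determine the running vertices, which leaves a finite holomorphic system for the critical exponents.

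Section 2 fixes the Feynman rules and states the classical results on which we rely. The bound on subtracted graphs is proved in Section 3. In Section 4 we pass from graphs to Green's functions, and in Section 5 we solve the resulting equations at the fixed point and deduce the main theorem. The appendix shows, in a scalar example, that minimal subtraction obeys no exponential bound graph by graph.

\section{Preliminaries on Yang--Mills theory}

We consider Euclidean $SU(N)$ Yang--Mills theory in dimension $D=4-2\ep$. Since the minimally subtracted beta function does not depend on the gauge parameter \cite{CW74}, we choose the Landau gauge. Apart from colour, the gluon and ghost propagators are
$$
\frac{k^2\delta_{\mu\nu}-k_\mu k_\nu}{(k^2)^2},\qquad \frac1{k^2}.
$$
The cubic gluon vertex is linear in the momenta, the ghost vertex is the momentum of the antighost, and the quartic vertex is a combination of the three tensors $\delta\delta$. Each loop comes with $d^Dk/\pi^{D/2}$ and one power of the {\bf bare coupling} $x=g_0^2N/(4\pi)^{D/2}$.

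Regularized amplitudes are understood as in \cite{Spe74,BM77}. They are distributions in four-dimensional external momenta, with formal indices obeying $\delta_{\mu\mu}=D$. Their value on a test function is the analytic continuation, sector by sector, of an integral over Schwinger parameters; it is the integral itself whenever that converges absolutely. Scaleless graphs vanish.

The full propagator of type $e\in\{\gl,\gh\}$ is the bare one multiplied by $d_e\big(x(k^2)^{-\ep}\big)$. The {\bf dressing function} $d_e(x)=1+O(x)$ is a formal series whose coefficients are meromorphic in $\ep$. In the notation of \cite{Sui08} it is the value of the Feynman rules on the inverse of the 1PI Green's function $G^e$. Changes of scale are generated by
$$
\partial=\ep\,x\frac{d}{dx}.
$$

We take from the literature the following two facts \cite{Sla72,Tay71,HV72,Hoo73,BM77}.
\begin{enumerate}
\item[(F1)] {\bf Slavnov--Taylor identities.} The bare gluon self-energy $\Sigma$ and the bare amputated connected four-gluon function $W$ satisfy
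$$
p_\mu p_\nu\Sigma_{\mu\nu}(p)=0,\qquad p_{1\mu}\,p_{2\nu}\,p_{3\rho}\,p_{4\sigma}W_{\mu\nu\rho\sigma}(p_1,\dots,p_4)=0 .
$$
\item[(F2)] {\bf Renormalizability.} There are series $Z_\gl,Z_\gh\in1+a\ep^{-1}\C[\ep^{-1}][[a]]$ such that, after the substitution
\begin{equation}\label{bare}
x=a\,Z_\gl^{-1}Z_\gh^{-2},
\end{equation}
the quotients $d_e/Z_e$ have no poles at $\ep=0$. The {\bf anomalous dimensions} $\eta_e=\partial\log Z_e$ depend on $a$ only, and $\eta_\gl=\frac{13}6a+\cdots$, $\eta_\gh=\frac34a+\cdots$.
\end{enumerate}
Both identities in (F1) express that the correlation functions of $\partial_\mu A_\mu$ in a covariant gauge are those of the free theory. In (F2) the renormalization scale is $1$, and the absence of a vertex factor from \eqref{bare} is Taylor's theorem that the ghost vertex needs no counterterm in the Landau gauge.

Differentiating \eqref{bare} gives $\partial a=\ep a-\beta(a)$, with the {\bf beta function}
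\begin{equation}\label{beta}
\beta(a)=a\,b(a),\qquad b=-\eta_\gl-2\eta_\gh=-\tfrac{11}3a+\cdots .
\end{equation}
By the double line rules \cite{Hoo74}, the colour factor of a self-energy graph with $L$ loops is a combination of the powers $N^{L-2h}$ with $0\le 2h\le L$. This form is preserved by the operations that produce the $Z_e$. Each of the series $f=b,\eta_\gl,\eta_\gh$ can therefore be written as
\begin{equation}\label{genus}
f=\sum_{L\ge1}f_L(N)\,a^L,\qquad f_L(N)=\sum_{0\le h\le L/2}f_{L,h}\,N^{-2h}.
\end{equation}

Throughout, $C$ denotes positive constants that may change from line to line and do not depend on $N$, on the graph or on the loop order. The gamma function is written $\G$.

\section{Subtracted amplitudes of Feynman graphs}

In this section we leave out colour factors, and each quartic vertex carries one of the three tensors $\delta\delta$.

A {\bf skeleton} is a connected graph $\Gamma$ with $n\in\{2,3,4\}$ labelled external legs, such that at least three lines (edges or external legs) leave every non-empty set of vertices. When $n=2$, the set of all vertices is exempt from this condition. We write $E$ for the number of internal edges and $L(\Gamma)$ for the loop number. Joining all external legs to a new vertex, the {\bf root}, produces a graph $\Gamma^*$.

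By a subgraph $\gamma$ we mean a connected subgraph of $\Gamma$ with at least one edge, possibly $\Gamma$ itself. Its {\bf legs} are the half-edges at its vertices that are not part of its edges, and $n(\gamma)$ is their number. We call $\gamma$ {\bf divergent} if $n(\gamma)\le4$. Note that $n(\gamma)\ge3$ unless $\gamma=\Gamma$ and $n=2$.

To turn an amplitude into a number we use a {\bf probe}, which is a polynomial tensor built from $\delta$ and the external momenta $p_1,\dots,p_n$. We contract the amplitude with it, multiply by $e^{-\sum p_i^2}$, and integrate each independent momentum with $d^4p/\pi^2$. For $n=2$ we admit only three probes, the first for ghost legs and the others for gluon legs:
\begin{equation}\label{probes}
q_1(2p^2),\qquad \frac{\delta_{\mu\nu}}{D-1}\,q_1(2p^2),\qquad p_\mu p_\nu\,q_2(2p^2).
\end{equation}
Here $q_1(y)=y^2-6y+6$ and $q_2(y)=y^2-8y+12$, so that
\begin{equation}\label{mellin}
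\begin{aligned}
m(u):=\int\frac{d^4p}{\pi^2}\,(p^2)^{1-u}q_1(2p^2)e^{-2p^2}&=2^{u-3}\,\G(3-u)\,u(u-1),\\
\int\frac{d^4p}{\pi^2}\,(p^2)^{2-u}q_2(2p^2)e^{-2p^2}&=2^{u-4}\,\G(4-u)\,u(u-1).
\end{aligned}
\end{equation}
The zeros at $u=0,1$ show that these probes annihilate all covariant polynomials of degree at most two. Only finitely many probes will be used, so constants may depend on them.

We give each internal edge a Schwinger parameter $\alpha_e>0$, its {\bf length}, and each external leg the length $1$. Let $s_v$ be the smallest length at the vertex $v$. For complex exponents $u=(u_e,u_v)$ attached to the internal edges and the vertices, we define the integrand
\begin{equation}\label{integrand}
I_\Gamma=\prod_e\frac{\alpha_e^{j_e+u_e}}{\G(j_e+u_e)}\;\prod_v s_v^{u_v}\;\;\Psi_{\Gamma^*}^{-2}\,\Psi_\Gamma^{\,\ep}\;\langle P\rangle ,
\end{equation}
to be integrated against $\prod_e d\alpha_e/\alpha_e$. Here $j_e=2$ for a gluon and $j_e=1$ for a ghost, and $\Psi_G=\sum_{T}\prod_{e\notin T}\alpha_e$ is the sum over spanning trees of $G$. The polynomial $P$ in the scalar products $k_e\cdot k_f$ is the contraction of the propagator numerators, the vertices and the probe. Its average is taken with the normalized weight $e^{-\sum\alpha_ek_e^2}$, where four components of the momenta flow through $\Gamma^*$ and the other $-2\ep$ through $\Gamma$; this average is a polynomial in $D$, apart from the factor $1/(D-1)$ in \eqref{probes}. For $u_v=0$, Eq.~\eqref{integrand} is the usual integrand of the probed amplitude with each propagator multiplied by $(k_e^2)^{-u_e}$.

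\subsection{Tight subgraphs}

Fix the lengths, and let $\rho(\gamma)$ be the length of the shortest leg of $\gamma$. We call $\gamma$ a {\bf cluster} if its {\bf gap} $g_\gamma=\max_{e\in\gamma}\alpha_e/\rho(\gamma)$ is less than $1$. Two clusters are nested or vertex-disjoint. A family of divergent subgraphs that are pairwise nested or vertex-disjoint is a {\bf forest}.

\begin{defn}
Put $\kappa=1/400$. By recursion on the number of edges, a divergent subgraph $\gamma$ is {\bf tight} if $\sigma(\gamma)<\kappa\rho(\gamma)$, where $\sigma(\gamma)$ is the total length of those edges of $\gamma$ that lie in no tight proper subgraph of $\gamma$.
\end{defn}

Using a total length here, rather than the largest length, is what will allow $\kappa$ to be independent of the size of the graph.

Let $S$ be a forest. For $\gamma\in S$, contracting the maximal smaller members of $S$ in $\gamma$ gives a graph $\bar\gamma$. Contracting the maximal members in $\Gamma^*$ gives $\Gamma^*/S$. These {\bf reduced graphs} partition the edges of $\Gamma^*$. Those of $\Gamma$ are defined in the same way.

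\begin{lma}\label{lma:region}
The tight subgraphs are clusters, and so form a forest. This forest equals $S$ if and only if
\begin{enumerate}
\item[(i)] for each $\gamma\in S$ the total length of $\bar\gamma$ is less than $\kappa\rho(\gamma)$;
\item[(ii)] every divergent proper subgraph of a $\bar\gamma$, and every divergent subgraph of $\Gamma^*/S$ avoiding the root, has total length at least $\kappa$ times that of its shortest leg within this reduced graph.
\end{enumerate}
\end{lma}
\begin{proof}
If (i) holds, then all edges of $\gamma\in S$ are shorter than $\kappa\rho(\gamma)$. Indeed, a maximal smaller member has a leg on an edge $f$ of $\bar\gamma$, so by induction its edges are shorter than $\kappa\alpha_f$. The same induction applies to tight subgraphs and gives the first claim. It follows also that, under (i), the shortest leg of a vertex or a proper subgraph of $\bar\gamma$ lies in $\bar\gamma$.

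If $S$ is the tight forest, then (i) holds by definition, and a subgraph violating (ii) would lift to a tight subgraph outside $S$. Conversely, assume (i) and (ii), and consider a smallest subgraph for which tightness and membership of $S$ disagree. By (i) it is not in $S$, so it is tight. Being a cluster, it is nested with or disjoint from each member of $S$. Its image in the appropriate reduced graph then violates (ii).
\end{proof}

Let $R_S$ be the set of lengths with tight forest $S$, and put $t_\gamma=\sigma(\gamma)/\kappa\rho(\gamma)$ for $\gamma\in S$. Multiplying all lengths in $\gamma$ by a common factor multiplies $t_\gamma$ by that factor. It changes neither the other $t_{\gamma'}$ nor condition (ii). Hence $R_S$ is a union of cubes
\begin{equation}\label{cube}
\alpha_e=\alpha_e^0\prod_{\gamma\in S,\ \gamma\ni e}t_\gamma,\qquad t\in(0,1)^S .
\end{equation}
Let $\Psi^S_G$ be the product of the polynomials $\Psi$ of the reduced graphs of $G$. On each cube we split the integrand as $I_\Gamma=\Xi F$, with
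$$
\Xi=(\Psi^S_\Gamma)^\ep\prod_e\frac{\alpha_e^{u_e}}{\G(j_e+u_e)}\prod_vs_v^{u_v},\qquad
F=\Big(\frac{\Psi_\Gamma}{\Psi^S_\Gamma}\Big)^{\ep}\,\Psi_{\Gamma^*}^{-2}\prod_e\alpha_e^{j_e}\,\langle P\rangle .
$$
The factor $\Xi$ is homogeneous in $t_\gamma$ of degree
$$
u_\gamma=L(\gamma)\ep+\sum_{e\in\gamma}u_e+\sum_{v\in\gamma}u_v .
$$
We will compare $F$ with
$$
w_S(\alpha)=(\Psi^S_{\Gamma^*})^{-2}\prod_e\alpha_e\prod_{v\text{ trivalent}}s_v^{-1/2},
$$
which has degree $(n(\gamma)-4)/2$ in $t_\gamma$, as one sees by counting the half-edges of $\gamma$.

\begin{lma}\label{lma:holo}
For $|\ep|\le1$, the function $F$ extends holomorphically to a neighbourhood of the polydisc $|t_\gamma|\le1$, on which $|F|\le C^{E+1}w_S(\alpha^0)$.

Let $\ell_\gamma$ be the operation on $I_\Gamma=\Xi F$ that sets $t_\gamma=0$ in $F$. It replaces the integrand of $\gamma$ by its Taylor term of degree $4-n(\gamma)$ in the momenta of the legs. The result is zero unless $\gamma$ is 1PI and has three or four legs, all of them gluons.
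\end{lma}
\begin{proof}
Let $0<|t_\gamma|<2$, and let $G$ be $\Gamma$ or $\Gamma^*$. The quantities $\sigma$ and $s_v$ are now computed from the $|\alpha_e|$. On complex functions on the oriented edges of $G$ we use the norm $\|k\|^2=\sum|\alpha_e||k_e|^2$. Let $K$ be the space of conserved flows on $G$, and $K_0$ the direct sum of the spaces of conserved flows on its reduced graphs. Both have dimension $L(G)$.

The restriction of $k\in K$ to $\bar\gamma$ is conserved except for the currents $k_f$ through at most four legs. It becomes conserved after subtracting a current on a spanning tree of $\bar\gamma$, of size at most $\sum_f|k_f|$ on each edge. This correction has squared norm at most $4\sigma(\gamma)\sum_f|k_f|^2$. The members of $S$ with a given half-edge $f$ as a leg form a chain. Along it, $\sigma$ starts below $2\kappa|\alpha_f|$ and is multiplied by at most $2\kappa$ at each step. Thus
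$$
\mathrm{dist}(k,K_0)^2\le\frac{16\kappa}{1-2\kappa}\|k\|^2\le\frac1{16}\|k\|^2 .
$$
As the dimensions agree, the orthogonal projections onto $K$ and $K_0$ satisfy $\|\Pi-\Pi_0\|\le1/4$.

The unitary operator $\Theta=\mathrm{diag}(\alpha_e/|\alpha_e|)$ is a scalar on each reduced graph, so it commutes with $\Pi_0$. For $k\in K$ we get $\|(1-\Pi)\Theta k\|\le\half\|k\|$. The matrix of the form $\sum\alpha_ek_e^2$ in a real orthonormal basis of $K$ is $Q_G=\Pi\Theta|_K$, and we conclude that
$$
\|Q_G^{-1}\|\le2,\qquad |\Psi_G(\alpha)|=|\det Q_G|\,\Psi_G(|\alpha|)\ge2^{-L(G)}|\Psi^S_G(\alpha)| .
$$
A spanning tree omits at least $L(\gamma)$ edges of $\gamma$, so $\Psi_G/\Psi_G^S$ is a polynomial in $t$, with constant term $1$. We have just bounded its modulus from below. The Borel--Carath\'eodory inequality on complex lines through the origin now gives $|\log(\Psi_G/\Psi_G^S)|\le CL(G)$ for $|t_\gamma|\le3/2$.

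The polynomial $P$ is a sum of monomials $\prod_jk_{e_j}\cdot k_{f_j}$ whose coefficients have total modulus at most $C^{E+1}$. Each edge occurs a bounded number of times in a monomial. For one monomial, consider the generating function
$$
\Big\langle\exp\sum_j\zeta_j|\alpha_{e_j}\alpha_{f_j}|^{1/2}\,k_{e_j}\cdot k_{f_j}\Big\rangle
=\det(1-Q_{\Gamma^*}^{-1}B_{\Gamma^*})^{-2}\det(1-Q_\Gamma^{-1}B_\Gamma)^{\ep},
$$
where $B_G$ is the matrix on $K$ of the quadratic form in the exponent. Since $\|B_G\|\le C\max|\zeta_j|$, the right-hand side is bounded by $C^{E+1}$ on a polydisc of fixed radius. Cauchy's estimate bounds the coefficient of $\prod\zeta_j$ by $C^{E+1}$. Thus each momentum $k_e$ costs a factor $|\alpha_e|^{-1/2}$: a gluon numerator costs $|\alpha_e|^{-1}$ and a trivalent vertex at most $s_v^{-1/2}$. Altogether,
\begin{equation}\label{punctured}
|F|\le C^{E+1}w_S(\alpha^0)\prod_{\gamma\in S}|t_\gamma|^{(n(\gamma)-4)/2},\qquad 0<|t_\gamma|\le3/2 .
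\end{equation}
The function $F$ is single-valued, so its singularity at $t_\gamma=0$ is removable if $n(\gamma)\ge3$.

To find the value there, integrate first over the loop momenta of $\gamma$. This gives a covariant function $V_\gamma(p)$ of the leg momenta, a polynomial times a Gaussian. The dependence of $F$ on $t_\gamma$ is through $t_\gamma^{(n(\gamma)-4)/2}V_\gamma(\sqrt{t_\gamma}\,p)$. The number of trivalent vertices has the parity of $n(\gamma)$, so $V_\gamma(-p)=(-1)^{n(\gamma)}V_\gamma(p)$. For $n(\gamma)=3,4$ the limit $t_\gamma\to0$ is therefore the stated Taylor term. For $n(\gamma)=2$ the probe annihilates the terms of degree $0$ and $2$, so $F$ is holomorphic and vanishes at $t_\gamma=0$. The bound on $F$ now follows from \eqref{punctured} and the maximum principle.

If $\gamma$ has a bridge, then $n(\gamma)=4$ and each side has three legs. Each side is odd in its momenta, so $V_\gamma(0)=0$. If $\gamma$ is 1PI and has a ghost leg, the gluon at that vertex belongs to $\gamma$. Its numerator is transverse, so the vertex may be replaced by the momentum of the leg. Ghost legs come in pairs, and $V_\gamma$ vanishes to second order.
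\end{proof}

\subsection{An exponential bound}

The {\bf subtracted amplitude} of a skeleton, for a given probe, is
\begin{equation}\label{M}
M_\Gamma(u,\ep)=\sum_S\int_{R_S}\ \prod_{\gamma\in S}(1-\ell_\gamma)\,I_\Gamma\ \prod_e\frac{d\alpha_e}{\alpha_e}.
\end{equation}
We define the {\bf imbalance} at a vertex by
$$
h_v=u_v-\ep+\half\sum_{f\text{ at }v}(u_f+\ep),
$$
where the sum is over half-edges and $u_f=0$ on external legs.

\begin{prop}\label{prop:bound}
For every skeleton, $M_\Gamma$ is holomorphic and bounded by $C^{E+1}$ on the domain
$$
\Omega_\Gamma=\Big\{(u,\ep):\ |\ep|<\tfrac1{40},\quad \max_e|u_e|<\tfrac1{40},\quad\sum_v|h_v|<\tfrac1{40}\Big\}.
$$
\end{prop}
\begin{proof}
We bound the integrand at each point of $R_S$. At a level $r>0$, call an edge of $\Gamma^*$ short if its length is less than $r$, and long otherwise. Deleting the long edges leaves some clusters, some isolated vertices, and the component of the root. Let $n_*(r)$ be the number of legs of the latter if $r>1$, and zero if $r\le1$. Let $\cN(r)$ be $n_*(r)$ plus the total number of legs of the clusters at level $r$. Put
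$$
\cD_*=\int_0^\infty n_*(r)\frac{dr}r,\qquad \cD=\int_0^\infty\cN(r)\frac{dr}r,\qquad\text{so that}\quad
e^{-\cD}=e^{-\cD_*}\prod_{\text{clusters}}g_\gamma^{\,n(\gamma)} .
$$

The largest monomial $\psi_G$ of $\Psi_G$ comes from a shortest spanning tree, which spans each component at each level. In particular it spans each member of $S$, so $\psi_G\le\Psi_G^S\le C^{E+1}\psi_G$. At the cost of a factor $C^{E+1}$ we replace $\Psi^S$ by $\psi$ in $w_S$ and $\Xi$, which become monomials in the lengths. The logarithm of a monomial is
$$
-\int_0^1(\text{degree in the short edges})\frac{dr}r+\int_1^\infty(\text{degree in the long edges})\frac{dr}r .
$$
For $r>1$, the degree of $\psi_{\Gamma^*}$ in the long edges is the number of these edges minus the number of components not containing the root. For $\psi_\Gamma$ one subtracts in addition $c_0-1$, where $c_0$ is the number of pieces into which the root component falls when the root is removed. Since $\Gamma$ is connected, $0\le c_0-1\le n_*(r)$. In counting degrees we share each long edge equally between its two ends.

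{\it The factor $\Xi$.} For $r\le1$, a cluster contributes to the degree
$$
u_\gamma=\sum_{v\in\gamma}h_v+\ep-\half\sum_{\text{legs}}(u_f+\ep).
$$
For $r>1$, an isolated vertex contributes $h_v$ and a cluster $\half\sum_{\text{legs}}(u_f+\ep)-\ep$, while the root component contributes $\half\sum_{\text{legs}}(u_f+\ep)-(c_0-1)\ep$. In both cases the total has modulus at most $(\cN(r)+1)/40$, and it is zero if $\cN(r)=0$. Hence
\begin{equation}\label{Xi}
|\Xi|\le C^{E+1}e^{\cD/20}.
\end{equation}

{\it The factor $F$.} For $w_S$ the degree is $\sum(n(\gamma)-4)/2$ when $r\le1$, the sum being over the clusters at level $r$. When $r>1$ it is $-n_*(r)/2-\sum(n(\gamma)-4)/2$, isolated vertices contributing zero. Thus
\begin{equation}\label{w}
w_S(\alpha)\le C^{E+1}e^{-\cD_*/2}\prod_{\text{clusters}}g_\gamma^{(n(\gamma)-4)/2}.
\end{equation}
The function $\prod(1-\ell_\gamma)F$ vanishes whenever some $t_\gamma$ does. By Lemma \ref{lma:holo} and the Schwarz lemma,
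\begin{equation}\label{schwarz}
\Big|\prod_{\gamma\in S}(1-\ell_\gamma)F\Big|\le C^{E+1}w_S(\alpha^0)\prod_{\gamma\in S}t_\gamma=C^{E+1}w_S(\alpha)\prod_{\gamma\in S}t_\gamma^{3-n(\gamma)/2}.
\end{equation}
The ratio $\kappa t_\gamma/g_\gamma$ is at most the number of edges of $\bar\gamma$, and the product of these numbers is at most $2^E$. So we may replace $t_\gamma$ by $g_\gamma$ on the right.

Next we show that the divergent clusters which are not tight are harmless. Let $\cF\supset S$ be the forest of all divergent clusters. For $\gamma\in\cF\setminus S$ put $y_\gamma=\sigma(\gamma)/\rho(\gamma)\ge\kappa$, and let $m_\gamma\ge1$ count the edges of $\gamma$ in no smaller member of $\cF$. Let $\gamma'$ run over those maximal smaller members of $\cF$ in $\gamma$ that are not tight. Since $\rho(\gamma')\le\max_{e\in\gamma}\alpha_e$,
$$
y_\gamma\le g_\gamma\Big(m_\gamma+\sum_{\gamma'}y_{\gamma'}\Big)\le g_\gamma\,m_\gamma\prod_{\gamma'}(1+y_{\gamma'}).
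$$
Each $\gamma'$ occurs for at most one $\gamma$, and $\sum m_\gamma\le E$. Multiplying these inequalities gives
\begin{equation}\label{loose}
\prod_{\gamma\in\cF\setminus S}g_\gamma\ \ge\prod_{\gamma\in\cF\setminus S}\frac{y_\gamma}{m_\gamma(1+y_\gamma)}\ \ge\ C^{-E}.
\end{equation}
We may therefore extend the product of the $g_\gamma^{3-n(\gamma)/2}$ from $S$ to $\cF$. Together with \eqref{w}, each divergent cluster now carries the factor $g_\gamma$, and each other cluster the factor $g_\gamma^{(n(\gamma)-4)/2}$. Both exponents are at least $n(\gamma)/10$. So \eqref{schwarz} is at most $C^{E+1}e^{-\cD/10}$, and by \eqref{Xi} the integrand of \eqref{M} is at most $C^{E+1}e^{-\cD/20}$.

{\it The integral.} This last bound does not mention $S$, and the $R_S$ partition the space of lengths. A vertex that meets both a short and a long edge contributes to $\cN(r)$. Hence $\sum_v\log(\max_{f\text{ at }v}\alpha_f/s_v)\le\cD$. Order the internal edges so that each $e$ shares a vertex with some $e'$ that is an earlier edge or an external leg. The coordinates $\log(\alpha_e/\alpha_{e'})$ have Jacobian $1$, and the sum of their moduli is at most $4\cD$. Consequently $\int e^{-\cD/20}\prod d\alpha_e/\alpha_e\le160^E$. Holomorphy follows by dominated convergence.
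\end{proof}

\begin{rem}\label{rem:conv}
Fix $\Gamma$, let the $u_e,u_v$ be fixed non-negative integer multiples of $\ep$, and let $\ep>0$ be small. Then $I_\Gamma$, and any product of operators $\ell_\gamma$ applied to it, is absolutely integrable over $R_S$. Indeed, $F$ vanishes at $t_\gamma=0$ when $\gamma$ has no loops, so such a term is at most a constant times $|\Xi|\,w_S(\alpha^0)\prod_{L(\gamma)=0}t_\gamma$. Count degrees as above, using \eqref{loose}. At a level $r\le1$, a tight cluster with a loop gives decay at rate $u_\gamma\ge\ep$, and any other cluster at rate at least $\half$. At a level $r>1$ with $\cN(r)>0$ the rate is at least $\half-O(\ep)$. The term is thus bounded by a multiple of $e^{-c\cD}$ for some $c>0$.
\end{rem}

\section{The equations for the Green's functions}

We now restore colour, and assume $N\ge4$. With $\tau=N^{-1}\tr$, the colour part of a propagator is the covariance of a Gaussian traceless Hermitian matrix $Y$,
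\begin{equation}\label{cov}
\E\,Y_{ij}Y_{kl}=N^{-1}\delta_{il}\delta_{jk}-N^{-2}\delta_{ij}\delta_{kl}.
\end{equation}
In 't~Hooft's normalization, the colour part of a vertex is $N^2$ times a combination of normalized traces, with coefficients independent of $N$. The invariant four-linear forms have a basis consisting of six forms of type $N^2\tau(Y_1Y_2Y_3Y_4)$ and three of type $N^2\tau(Y_1Y_2)\tau(Y_3Y_4)$. Multiplied by the three tensors $\delta\delta$, they span a space $\cV\simeq\C^{27}$ of quartic vertices.

From now on each quartic vertex of a skeleton is labelled by a basis vector of $\cV$, with respect to a fixed ordering of its half-edges. Sums over skeletons include the sum over labels. We write $c_\Gamma$ for the product of the colour factor, the sign and $1/\Sym(\Gamma)$. For $n=4$ it is a vector in $\C^9$, and for $n=2$ it is the coefficient of $N^2\tau(Y_1Y_2)$.

\begin{lma}\label{lma:colour}
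For $n=2,4$ and $L\le N$ we have $\sum_{L(\Gamma)=L}|c_\Gamma|\le C^{L+1}$.
\end{lma}
\begin{proof}
Every graph arises from a plane tree rooted at the first external leg, by pairing $2L$ of its free half-edges. There are at most $C^{L+1}$ such trees, with all types and labels included. By \eqref{cov}, contracting an edge of the tree replaces $N^4\tau(AY)\tau(BY)$ by $N^2(\tau(AB)-\tau(A)\tau(B))$. The colour factor of the tree is therefore $N^2$ times a combination of products of normalized traces, with coefficients of total modulus at most $C^{L+1}$.

Take one such product and expand all pairings by \eqref{cov}. The sum of the moduli of all resulting coefficients is obtained by changing the minus sign in \eqref{cov} into a plus and replacing the external matrices by $1$. It thus has the form $\E\prod_j\tau(\tilde Y^{m_j})$ with $\sum m_j=2L$. Here $\tilde Y$ is a normalized GUE matrix plus an independent Gaussian multiple of the identity with variance $N^{-2}$. This expectation is at most $\E\|\tilde Y\|^{2L}$. The standard estimate $\mathbb P(\|\tilde Y\|>C+s)\le Ce^{-Ns^2/C}$ (see \cite[Section 4.4]{Ver18}) bounds it by $C^L(1+L/N)^L$.
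\end{proof}

\subsection{Running vertices}

Let $n=3$ or $4$, and $s>0$. Consider the 1PI skeletons $\gamma$ with $n$ gluon legs and at least one loop, with bare vertices and full propagators. Take the Taylor term of degree $4-n$ of the integrand of $\gamma$, and integrate it over those lengths for which $\gamma$ is tight when its legs have length $s$. Sum over $\gamma$ with the usual weights and add the bare vertex. We call the result the {\bf running vertex}.

At each order in $x$ these integrals converge for small $\ep>0$, by Remark \ref{rem:conv} applied to $\ell_\gamma I_\gamma$ with enough probes to separate the Taylor coefficients. By scaling, the running vertex is a series in $xs^\ep$, and by construction it is symmetric in its legs. For $n=4$ we denote it by $\lambda_4(xs^\ep)\in\cV$.

For $n=3$ its colour part is built from structure constants. It is therefore invariant under the outer automorphism of $su(N)$, and hence a multiple of the structure constants. The only totally antisymmetric covariant tensor linear in the momenta is $\delta_{\mu\nu}(p_1-p_2)_\rho+\text{cyclic}$. So the running vertex is a scalar $\lambda_3(xs^\ep)$ times the bare one.

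Let $i$ run over the internal edges and the vertices of $\Gamma$. Given series $f_i=\sum_kf_{i,k}x^k$, we put
$$
M_\Gamma(\partial)[f]=\sum_{(k_i)}M_\Gamma\big((k_i\ep)_i,\ep\big)\prod_if_{i,k_i}x^{k_i}.
$$
In other words, the variable $u_i$ is replaced by $\partial$ acting on $f_i$. We take $f_i=d_\gl$ or $d_\gh$ on an edge, $f_i=1$ at a ghost vertex, and $f_i=\lambda_3$ at a cubic vertex. At a quartic vertex, $f_i$ is the coordinate of $\lambda_4$ given by the label.

\begin{prop}\label{prop:eff}
The value on a probe of either bare self-energy, or of the function $W$, is
$$
\sum_\Gamma x^{L(\Gamma)}c_\Gamma\,M_\Gamma(\partial)[f],
$$
where the sum is over the skeletons with the corresponding external legs. This holds order by order in $x$, for small $\ep>0$.
\end{prop}
\begin{proof}
We use the formula for the coproduct on Green's functions of \cite{Sui07,Sui08}, or rather the count of symmetry factors that it expresses. A sum over graphs with a disjoint family of 1PI subgraphs, with weight $1/\Sym$, equals the sum over the quotient graphs, with weight $1/\Sym$, in which the weighted sum of subgraphs is inserted at each vertex and, repeatedly, in each edge.

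Applied to edges, this writes the Green's function as a sum over skeletons with full propagators and bare vertices. Split each integral into the regions $R_S$. On $R_S$ expand $1=\prod_{\gamma\in S}(\ell_\gamma+(1-\ell_\gamma))$, and collect the terms according to the set $A$ of maximal $\gamma$ for which $\ell_\gamma$ is chosen:
$$
1=\sum_A\ \prod_{\gamma\in A}\ell_\gamma\prod_{\gamma\in S'}(1-\ell_\gamma).
$$
Here $A$ runs over the disjoint subfamilies of $S$, and $S'$ consists of the members of $S$ contained in no member of $A$. All terms are integrable by Remark \ref{rem:conv}. By Lemma \ref{lma:holo}, we may assume that the members of $A$ are 1PI with three or four gluon legs.

The quotient $\Gamma'=\Gamma/A$ is then a skeleton, and $S'$ becomes a forest in it. If $\gamma\in A$ becomes the vertex $v$, then $\rho(\gamma)=s_v$. By Lemma \ref{lma:region}, the condition $\alpha\in R_S$ splits into two parts. The lengths on $\Gamma'$ must lie in $R_{S'}$. Each $\gamma\in A$, with legs of length $s_v$, must have as its tight subgraphs the members of $S$ that it contains. Summing over these inner forests and over $\gamma$ produces the running vertex at $v$ with $s=s_v$. Its term of order $x^k$ is proportional to $s_v^{k\ep}$, which is the factor $s_v^{u_v}$ in \eqref{integrand}.

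For $\gamma'\in S'$, the operator $\ell_{\gamma'}$ extracts the homogeneous part of degree $u_{\gamma'}$ under a rescaling of $\gamma'$. Such a rescaling carries the inner integration domains along with the $s_v$. After the inner integrations, $\ell_{\gamma'}$ is therefore the corresponding operator for $\Gamma'$, and the sum over $S'$ gives $M_{\Gamma'}$.

It remains to see that all insertions occur, that is, that inserting a 1PI skeleton $\gamma$ at a vertex of a skeleton $\Gamma'$ gives a skeleton. The only skeleton with a self-loop is the one-vertex self-energy graph. Its integrand does not depend on $p$ and is annihilated by the probes, so we may omit it. Suppose then that $\Gamma'$ has no self-loop, and that a set $U$ of vertices violates the skeleton condition after the insertion. It must split the vertices of $\gamma$. At least two edges of $\gamma$ then leave $U$, and so nothing else does. If $U\subset\gamma$, this contradicts the skeleton condition for $\gamma$. Otherwise at least three lines leave $U\setminus\gamma$, all of them legs of $\gamma$. At most one line then leaves $U\cup\gamma$, which is impossible in $\Gamma'$.
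\end{proof}

\subsection{The Slavnov--Taylor identities}

We apply Proposition \ref{prop:eff} to the three probes \eqref{probes}, and to three probes for $W$. The latter are $p_{1\mu}p_{2\nu}p_{3\rho}p_{4\sigma}$ times one of the polynomials
\begin{equation}\label{stu}
(p_1\cdot p_2)(p_3\cdot p_4),\qquad(p_1\cdot p_3)(p_2\cdot p_4),\qquad(p_1\cdot p_4)(p_2\cdot p_3).
\end{equation}
By \eqref{mellin} and (F1), and with the sign of the self-energy absorbed in $c_\Gamma$,
\begin{subequations}\label{sys}
\begin{align}
m(\partial)\,d_e^{-1}&=\sum_\Gamma x^{L(\Gamma)}c_\Gamma M_\Gamma(\partial)[f]&&(e=\gl,\gh),\label{sysa}\\
0&=\sum_\Gamma x^{L(\Gamma)-1}c_\Gamma M_\Gamma(\partial)[f]&&(\text{longitudinal self-energy}),\label{sysb}\\
0&=\sum_\Gamma x^{L(\Gamma)}c_\Gamma M_\Gamma(\partial)[f]&&(\text{four gluons}).\label{sysc}
\end{align}
\end{subequations}
These are $2+1+27$ equations for as many series. We need their lowest terms.

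\begin{ex}\label{ex:low}
The one-loop graphs in \eqref{sysb} are the gluon loop, with two cubic vertices, and the ghost loop. They have no subtractions. For the ghost loop,
$$
\int\frac{d^Dk}{\pi^{D/2}}\frac{(p\cdot k)\,\big(p\cdot(k+p)\big)}{k^2(k+p)^2}=-\Big(\frac1{4\ep}+O(1)\Big)(p^2)^{2-\ep},
$$
so $c_\Gamma M_\Gamma(0,0)\ne0$ by \eqref{mellin}. By \eqref{sysb} at order $x^0$, the gluon loop has the opposite value, which we call $B_3$. It is non-zero and independent of $N$.

The tree graphs in \eqref{sysc} are the gluon exchanges, which do not involve $\lambda_4$, and the single vertex. The latter contributes $B_4\lambda_4$, where $B_4$ is the Gram matrix of the polynomials \eqref{stu} for the Gaussian weight, tensored with the identity of $\C^9$. On complex null momenta these polynomials are proportional to the squares of the three Mandelstam variables. They are thus linearly independent, and $B_4$ is invertible.
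\end{ex}

It follows that order $x^k$ of \eqref{sysb} determines the $k$-th coefficient of $\lambda_3$ from the $d_e$ and the lower coefficients of $\lambda_3,\lambda_4$. Order $x^k$ of \eqref{sysc} then determines that of $\lambda_4$. By induction all these coefficients are meromorphic at $\ep=0$, and \eqref{sys} holds in $\C((\ep))[[x]]$.

We now remove the poles. Put
$$
X=x\,d_\gl\,d_\gh^2,\qquad\phi_e=\partial\log d_e,\qquad\text{so that}\quad\partial X=X(\ep+\phi_\gl+2\phi_\gh).
$$
Let $\cO=\C[[\ep,a]]$. By (F2) we have $X\in a+a^2\cO$, so that $\cO=\C[[\ep,X]]$, and also
\begin{equation}\label{phi}
\partial=(\ep-b(a))\,a\frac d{da},\qquad\phi_e=\eta_e(a)+\partial\log(d_e/Z_e)\in a\cO .
\end{equation}
We factorize $f_i=z_i\hat f_i$. On edges we take $z_i=f_i$. At ghost, cubic and quartic vertices we take
$$
z_v=1,\qquad z_v=d_\gh/d_\gl,\qquad z_v=d_\gh^2/d_\gl,
$$
respectively. The only $\hat f_i$ different from $1$ are then $\hat\lambda_3$ and the coordinates of $\hat\lambda_4$. These factors are chosen so that, for every vertex $v$, of valence $n(v)$,
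\begin{equation}\label{ST}
\Big(z_v\prod_{f\text{ at }v}d_f^{1/2}\Big)^{2/(n(v)-2)}=\frac Xx .
\end{equation}
That the left-hand side does not depend on $v$ is the relation generating the Slavnov--Taylor Hopf ideal of \cite{Sui08}. Multiplying over all vertices, we find that $x^{L(\Gamma)}\prod_iz_i$ equals $X^{L(\Gamma)}/d_e$ for a self-energy graph of type $e$, and $X^{L(\Gamma)}d_\gh^2/d_\gl$ for a four-gluon graph.

Let $\phi_i=\partial\log z_i$, so that $\partial\circ z_i=z_i\circ(\partial+\phi_i)$. We may compute $M_\Gamma(\partial)$ from the Taylor series of $M_\Gamma$ at the origin, which converges $\ep$-adically at each order in $x$. The system becomes
\begin{subequations}\label{ren}
\begin{align}
m(\partial-\phi_e)\,1&=\sum_\Gamma X^{L(\Gamma)}c_\Gamma M_\Gamma(\partial+\phi)[\hat f],\label{rena}\\
0&=\sum_\Gamma X^{L(\Gamma)-1}c_\Gamma M_\Gamma(\partial+\phi)[\hat f],\label{renb}\\
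0&=\sum_\Gamma X^{L(\Gamma)}c_\Gamma M_\Gamma(\partial+\phi)[\hat f],\label{renc}
\end{align}
\end{subequations}
with the same graphs and probes as in \eqref{sys}.

\begin{lma}
The series $\hat\lambda_3$ and the coordinates of $\hat\lambda_4$ lie in $\cO$.
\end{lma}
\begin{proof}
The operator $\partial+\phi_i$ maps each power of the maximal ideal of $\cO$ into the next. Hence $M_\Gamma(\partial+\phi)$ takes arguments in $\cO$ to values in $\cO$. Expand $\hat\lambda_3$ and $\hat\lambda_4$ in powers of $X$. Their constant terms are the bare vertices; suppose that the coefficients of order less than $k$ have no poles. We have $(\partial+\phi_i)X^k=k\ep X^k+O(X^{k+1})$. At order $X^k$ of \eqref{renb}, the new coefficient of $\hat\lambda_3$ is therefore multiplied by $2B_3+O(\ep)$, and all other terms are free of poles. So this coefficient has no pole. The same argument applies to \eqref{renc} and $\hat\lambda_4$, with the invertible matrix $B_4$.
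\end{proof}

\section{The beta function}

One cannot bound the solution of \eqref{ren} directly by Proposition \ref{prop:bound}. A term $X^k$ in one of the arguments shifts an exponent by about $k\ep$, which leaves $\Omega_\Gamma$ for large $k$. We will see that the beta function is determined by much less than the full solution.

Let $a_*=-\frac3{11}\ep+\cdots$ be the formal {\bf fixed point}, defined by $b(a_*)=\ep$. Let $\theta\in\C[[\ep]]$ be the value of $X$ at $a=a_*$, and put $y=X-\theta$. Since $\theta=a_*+O(a_*^2)$, we can use $\theta$ instead of $\ep$ as a variable, and $\cO=\C[[\theta,y]]$. The elements $y$ and $\ep-b(a)$ generate the same ideal $J$. By \eqref{phi}, the derivation $\partial$ maps $\cO$ into $J$, and it acts on $J/J^2$ as multiplication by the {\bf critical exponent}
\begin{equation}\label{omega}
\omega=-a_*b'(a_*)=\tfrac{11}3\theta+\cdots .
\end{equation}
We collect the thirty unknown series into a vector and expand it to first order,
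$$
\xi=(\phi_\gl,\phi_\gh,\hat\lambda_3,\hat\lambda_4)\equiv\xi^0(\theta)+\xi^1(\theta)\,y\pmod{y^2}.
$$
From \eqref{phi} and the formula for $\partial X$ we read off
\begin{equation}\label{exponents}
\phi_e^0=\eta_e(a_*),\qquad\ep=-\phi^0_\gl-2\phi^0_\gh,\qquad\omega=\theta\,(\phi^1_\gl+2\phi^1_\gh).
\end{equation}

\begin{prop}\label{prop:fixed}
There are constants $r_0,C>0$ such that, for every $N\ge4$, the series $\xi^0$ and $\xi^1$ agree modulo $\theta^{N-1}$ with functions that are holomorphic and bounded by $C$ for $|\theta|<r_0$.
\end{prop}
\begin{proof}
On $\cO/J^2$, with basis $1,y$, the operator $\partial+\phi_i$ is triangular. Its diagonal entries are $\phi_i^0$ and $\phi_i^0+\omega$, and its off-diagonal entry is $\phi_i^1$. Write $M=M_\Gamma((\phi_j^0)_j,\ep)$, and let $M^{(i)}$ be the same value with $\phi_i^0$ replaced by $\phi_i^0+\omega$. Then, modulo $y^2$,
\begin{equation}\label{jet}
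M_\Gamma(\partial+\phi)[\hat f]\equiv M\prod_j\hat f_j^0+y\sum_i\Big(M^{(i)}\hat f_i^1+\frac{M^{(i)}-M}\omega\,\phi_i^1\hat f_i^0\Big)\prod_{j\ne i}\hat f_j^0 ,
\end{equation}
and similarly for the left-hand side of \eqref{rena}. Insert this in \eqref{ren}, put $X=\theta+y$, and express $\ep$ and $\omega$ by \eqref{exponents}. The coefficients of $1$ and $y$ give sixty equations for $(\xi^0,\xi^1)$. Let $\Phi=(\Phi^0,\Phi^1)$ be what remains of them when the graphs with more than $N$ loops are dropped. Our formal series satisfy
\begin{equation}\label{approx}
\Phi\big(\theta,\xi^0(\theta),\xi^1(\theta)\big)=O(\theta^{N-1}).
\end{equation}
We now regard $\theta,\xi^0,\xi^1$ as independent complex variables, near the base point $(0,\xi^0(0),\xi^1(0))$.

At $\theta=0$ we have $\omega=0$, and only graphs with at most two loops contribute. By Example \ref{ex:low}, $\Phi^0$ is then of the form
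$$
\Big(m(-\phi^0_\gl),\quad m(-\phi^0_\gh),\quad A_1\,(\hat\lambda_3^0)^2+A_2,\quad B_4\hat\lambda_4^0+A_3\,(\hat\lambda_3^0)^2\Big),
$$
where the $A_j$ depend only on $\phi^0_\gl,\phi^0_\gh$, and $A_1(0)=B_3$. At the base point $\phi_e^0=0$, $\hat\lambda_3^0=1$, and $\hat\lambda_4^0$ is the bare vertex. The derivative of $\Phi^0$ with respect to $\xi^0$ is therefore block triangular, with invertible diagonal blocks $\frac14,\frac14,2B_3,B_4$. By \eqref{jet}, $\Phi^1$ is affine in $\xi^1$ at $\theta=0$, and its linear part is block triangular with the same diagonal blocks. These blocks do not depend on $N$, and the remaining coefficients are bounded uniformly in $N$. Hence $\xi^1(0)$ is bounded uniformly in $N$, and so is the inverse of the Jacobian of $\Phi$ with respect to $(\xi^0,\xi^1)$.

Next we check that the arguments in \eqref{jet} lie in $\Omega_\Gamma$. Take $u_i=\phi_i^0$. At a ghost, cubic or quartic vertex without external legs, the imbalance is respectively
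$$
\half\phi^0_\gl+\phi^0_\gh+\half\ep,\qquad
(\phi^0_\gh-\phi^0_\gl)+\tfrac32\phi^0_\gl+\half\ep,\qquad
(2\phi^0_\gh-\phi^0_\gl)+2\phi^0_\gl+\ep .
$$
All three vanish identically, because $\ep=-\phi_\gl^0-2\phi_\gh^0$; this is the infinitesimal form of \eqref{ST}. The external legs contribute at most $2\max_e|\phi_e^0|$ to $\sum_v|h_v|$, and the shift of one exponent by $\omega$ contributes at most $|\omega|$. These bounds do not depend on the size of $\Gamma$.

On a polydisc of fixed radius around the base point, all arguments thus lie in $\Omega_\Gamma$, with a fixed margin in each single variable $u_i$. Proposition \ref{prop:bound}, and Cauchy's estimate for the difference quotients, show that the coefficients in \eqref{jet} are holomorphic there and bounded by $C^{L(\Gamma)+1}$; we have used that $E\le3L(\Gamma)+1$. By Lemma \ref{lma:colour}, the graphs with $L$ loops, for $2\le L\le N$, contribute at most $C^L|\theta|^{L-2}$ to $\Phi$. After shrinking the polydisc, $\Phi$ is holomorphic and bounded on it, with radius and bound independent of $N$.

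The implicit function theorem now gives a holomorphic solution of $\Phi=0$ through the base point. Its radius and bound depend only on those of $\Phi$ and on the norm of the inverse Jacobian. By \eqref{approx} and the invertibility of the Jacobian, it agrees with the formal series modulo $\theta^{N-1}$.
\end{proof}

In minimal subtraction the series $b$ does not depend on $\ep$, and it can therefore be recovered from the exponent $\omega$. This gives our main result.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that, for each of the series $f=b,\eta_\gl,\eta_\gh$ of minimally subtracted $SU(N)$ Yang--Mills theory, the coefficients in \eqref{genus} satisfy
$$
|f_{L,h}|\le C^L\,L^{2h}\qquad(L\ge1,\quad0\le h\le L/2).
$$
\end{thm}
\begin{proof}
Differentiating $\ep=b(a_*)$ with respect to $\theta$ and using \eqref{omega} gives $\ep'=-\omega\,a_*'/a_*$. Since $a_*=\theta+\cdots$, this integrates to
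\begin{equation}\label{astar}
a_*(\theta)=\theta\,\exp\int_0^\theta\Big(-\frac{\ep'(s)}{\omega(s)}-\frac1s\Big)ds .
\end{equation}
Let $N\ge4$. In \eqref{exponents} and \eqref{astar}, replace $\xi^0$ and $\xi^1$ by the functions of Proposition \ref{prop:fixed}. Both $-\ep'$ and $\omega/\theta$ equal $11/3$ at $\theta=0$. So \eqref{astar} defines a bounded holomorphic function on a disc independent of $N$, with derivative $1$ at the origin. It agrees with $a_*$ modulo $\theta^{N-1}$. Its inverse $\theta(a)$ is holomorphic on a disc independent of $N$ as well. By \eqref{exponents}, the uniformly bounded function $\phi_e^0(\theta(a))$ agrees with $\eta_e(a)$ modulo $a^{N-1}$. Cauchy's estimate and \eqref{beta} give
\begin{equation}\label{largeN}
|f_L(N)|\le C^L\qquad\text{for }N\ge\max(4,L+2).
\end{equation}

By \eqref{genus}, $f_L(N)$ is a polynomial of degree at most $L$ in the variable $L/N$, with coefficients $f_{L,h}L^{-2h}$. We interpolate it at $N=4L,\dots,5L$, where \eqref{largeN} applies. The nodes lie in $[0,1]$ and are at least $1/(25L)$ apart. The coefficients of the $j$-th Lagrange polynomial are therefore at most $2^L(25L)^L/\big(j!\,(L-j)!\big)$ in modulus. The sum of these numbers over $j$ is at most $(100e)^L$, which proves the theorem.
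\end{proof}

\begin{corl}[Convergence at large $N$]
For every $h\ge0$, the coefficient of $N^{-2h}$ in the beta function converges for $|a|<1/C$. The same holds for the gluon and ghost anomalous dimensions in the Landau gauge.

In the planar limit, the fixed point $a_*$ and the exponent $\omega$ are holomorphic functions of $\ep$ near $0$. Moreover, there is a $c>0$ such that the bare coupling $x$ is a holomorphic function of $a$ for $|a|<c\min(1,|\ep|)$.
\end{corl}
\begin{proof}
The first part follows from $L^{2h/L}\to1$. The inverse function theorem then applies to $b(a_*)=\ep$, and $\omega$ is given by \eqref{omega}. Finally, $\partial x=\ep x$ and \eqref{phi} give
$$
x=a\exp\int_0^a\frac{b(s)}{\ep-b(s)}\frac{ds}s ,
$$
and $|b(s)|<|\ep|$ on the stated disc.
\end{proof}

In the planar theory, the formal diffeomorphism of the coupling that comes from the Birkhoff decomposition is thus a germ of a holomorphic diffeomorphism.

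\begin{corl}[Absence of renormalons]
For all $N\ge2$ and $L\ge1$,
$$
|b_L(N)|\le C^L\Big(1+\frac LN\Big)^L .
$$
The Borel transform $\sum_Lb_L(N)\,t^L/L!$ is holomorphic for $|t|<N/(eC)$. In particular, it has no singularity at the renormalon position $t=3k/11$ as soon as $N>3eC|k|/11$.
\end{corl}
\begin{proof}
We have $\sum_{2h\le L}(L/N)^{2h}\le(1+L/N)^L$. Now apply the root test and Stirling's formula.
\end{proof}

\begin{rem}
We have not tried to make $C$ small, so for $N=3$ the corollary gives a factorial bound but does not exclude a particular renormalon. The obstacle to including quarks is the estimate of the numerator in Lemma \ref{lma:holo}. A contraction $\tr(\gamma_{\mu_1}\cdots\gamma_{\mu_k})\,\tr(\gamma_{\mu_1}\cdots\gamma_{\mu_k})$ of two Dirac traces is proportional to the $k$-th derivative of $(\cosh s)^D$ at $s=0$. For non-integer $D$ this grows factorially with $k$.
\end{rem}

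\appendix
\section{Individual graphs}

One might hope that minimal subtraction removes renormalons from the beta function one graph at a time. It does not, already for planar graphs in massless $\phi^4$ theory. The contribution of a graph to the renormalization group functions is, up to normalization, its loop number times the residue of its counterterm at $\ep=0$ \cite{CK}. The {\it sunset} is the self-energy graph with two vertices joined by three edges. Let $\Gamma_{m,n}$ be the sunset with a chain of $m$ sunsets inserted in its first edge and a chain of $n$ in its second. Let $r_{m,n}\,p^2$ be the residue of its counterterm.

\begin{prop}
There is no constant $C$ such that $|r_{m,n}|\le C^{m+n+1}$ for all $m,n$.
\end{prop}
\begin{proof}
At $p^2=1$, the sunset with propagator exponents $1+u,1+v,1$ is
$$
G(u,v)=\frac{\G(1-\ep-u)\,\G(1-\ep-v)\,\G(1-\ep)\,\G(u+v+2\ep-1)}{\G(1+u)\,\G(1+v)\,\G(3-3\ep-u-v)} .
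$$
Write $G(0,0)=-B(\ep)/4\ep$, so that $B(0)=1$. The function
$$
H(u,v,\ep)=B(\ep)^{(u+v)/\ep}\,(u+v+\ep)\,G(2u,2v)
$$
is holomorphic at the origin. Let $H_k$ be its homogeneous part of degree $k=m+n$.

Contracting a 1PI subgraph with four legs leaves a scaleless integral, so only the inserted sunsets have to be subtracted. Up to sign, the counterterm is then the pole part of
$$
(4\ep)^{-k}\sum_{i,j}(-1)^{i+j}\binom mi\binom nj\frac{H(i\ep,j\ep,\ep)}{(i+j+1)\,\ep}.
$$
Only $H_k(i,j,1)$ contributes to the residue. We may replace it by $H_k(-1-j,j,1)$: the difference, divided by $i+j+1$, is a polynomial of degree less than $k$, and the alternating sum annihilates it. Summing over $i$ gives
$$
\pm4^k\,r_{m,n}=\sum_{j=0}^n(-1)^j\binom nj\frac{m!\,j!}{(m+j+1)!}\,H_k(-1-j,j,1).
$$
For fixed $k$ this system is triangular. It expresses $H_k(-1-n,n,1)$ through the $4^kr_{k-j,j}$ with $j\le n$, with coefficients that grow at most polynomially in $k$ when $n$ is fixed. An exponential bound on the residues would therefore make all the functions
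$$
H\big(-(n+1)z,\,nz,\,z\big)=-\frac{\G(1+(2n+1)z)\,\G(1-(2n+1)z)\,\G(1-z)}{2B(z)\,\G(1-(2n+2)z)\,\G(1+2nz)\,\G(3-z)}
$$
holomorphic in the disc $|z|<1/(4C)$. But for large $n$ this function has a pole at $z=1/(2n+1)$.
\end{proof}

\end{document}
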